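\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cq}{\hfill$\square$\medskip}
\newcommand{\proof}{\noindent{\bf Proof:} }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{\bf Polar points and Hausdorff measure\\ for nonlinear stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider systems of $d$ stochastic heat equations on the line, with Lipschitz coefficients and multiplicative space-time white noise. In the critical dimension $d=6$, we prove that every point at which the diffusion matrix is invertible is polar. Polarity was previously known for Lebesgue almost every point. We also obtain the optimal upper bound for the probability of hitting a small ball, and we exclude multiple points in all critical dimensions. For $d\geq7$ we find the exact Hausdorff measure function of the range.
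\end{abstract}

\section{Introduction}

This paper is concerned with the range of the solution $u=(u(t,x))_{t\geq0,\,x\in\R}$ of the system
\begin{equation}\label{spde}
\partial_tu=\partial_x^2u+b(u)+\sigma(u)\dot W,\qquad u(0,\cdot)=u_0 .
\end{equation}
Here $u$ takes values in $\R^d$ and $\dot W$ is a vector of $d$ independent space-time white noises. Throughout, $b:\R^d\to\R^d$ and $\sigma:\R^d\to\R^{d\times d}$ are Lipschitz, and $u_0$ is deterministic, measurable and bounded. One may picture $u(t,\cdot)$ as a string that moves randomly in $\R^d$.

For $p=(t,x)$, set
$$G_p(s,y)={\bf 1}_{\{0<s<t\}}\,(4\pi(t-s))^{-1/2}\exp\Big(-\frac{(x-y)^2}{4(t-s)}\Big).$$
Equation (\ref{spde}) is understood in the sense of Walsh \cite{Wal}:
$$u(p)=e^{t\partial_x^2}u_0(x)+\int G_p\,b(u)\,ds\,dy+\int G_p\,\sigma(u)\,dW .$$
It has a unique solution with moments bounded on finite time intervals, and this solution is continuous on $(0,\infty)\times\R$. Its increments are governed by the metric
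$$\Delta((t,x),(s,y))=\max(|t-s|^{1/4},|x-y|^{1/2}),$$
for which the parameter space has dimension $6$.

A point $z\in\R^d$ is {\it polar} if a.s. $u(t,x)\neq z$ for all $t>0$ and $x\in\R$. For smooth and uniformly elliptic coefficients, points are non-polar when $d\leq5$ and polar when $d\geq7$. The case $d=6$ was left open by Dalang, Khoshnevisan and Nualart \cite{DKN}. Our first theorem settles it, without any smoothness assumption. From now on $I$ is a compact rectangle in $(0,\infty)\times\R$ with nonempty interior, and $B(z,r)$ denotes a closed ball.

\begin{theorem}\label{polar}
Let $K\subset\R^d$ be a compact set on which $\sigma$ has rank at least $6$. There is a constant $C$ such that, for every $z\in K$ and $r\in(0,1/2)$,
$$\P\big(u(I)\cap B(z,r)\neq\varnothing\big)\leq \frac{C}{\log(1/r)} .$$
In particular, if $d=6$, every point $z$ such that $\sigma(z)$ is invertible is polar.
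\end{theorem}

For $d=6$ and smooth uniformly elliptic coefficients, the capacity estimate of Dalang and Pu \cite{DP} gives a lower bound of the same order. The condition on the rank cannot be lowered. Indeed, if $b=0$, $u_0=0$ and $\sigma$ is a constant orthogonal projection of rank $5$, then $u$ hits $0$ with positive probability.

When the rank is larger, we get the following bound in terms of Hausdorff measure.

\begin{theorem}\label{hitting}
Let $\ell\geq7$, and let $K\subset\R^d$ be a compact set on which $\sigma$ has rank at least $\ell$. There is a constant $C$ such that, for every compact $A\subset K$,
$$\P\big(u(I)\cap A\neq\varnothing\big)\leq C\,\HH^{\ell-6}(A).$$
\end{theorem}

We next consider multiple points. A point is {\it $k$-multiple} if it is the image under $u$ of $k$ distinct points of $(0,\infty)\times\R$.

\begin{theorem}\label{multiple}
Suppose that $(k-1)d\geq 6k$. Then a.s. there is no $k$-multiple point $z$ such that $\sigma(z)$ is invertible.
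\end{theorem}

This covers the four critical cases $(k,d)=(2,12)$, $(3,9)$, $(4,8)$ and $(7,7)$. Finally, we identify the Hausdorff measure function of the range above the critical dimension. We write $\HH^\varphi$ for the Hausdorff measure with gauge $\varphi$.

\begin{theorem}\label{gauge}
For small $r>0$, set
$$\varphi(r)=r^6\log\log\frac1r .$$
\begin{description}
\item{\rm(i)} $\HH^\varphi(u(I))<\infty$ a.s.
\item{\rm(ii)} If $d\geq7$ and $\sigma$ is everywhere invertible, then $\HH^\varphi(u(I))>0$ a.s.
\end{description}
\end{theorem}

We now compare these statements with earlier work. For the linear equation, Mueller and Tribe \cite{MT} proved that points are hit exactly when $d<6$, and that double points exist exactly when $d<12$. Critical dimensions for general Gaussian fields are treated in \cite{DMX1}, \cite{DLMX} and recently \cite{HLX}, following Talagrand \cite{Tal1,Tal2}. The Gaussian counterpart of Theorem \ref{gauge} is due to Talagrand \cite{Tal1} and to Luan and Xiao \cite{LX}.

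For multiplicative noise with smooth coefficients, Malliavin calculus was used in \cite{DKN} (on a bounded interval) to estimate hitting probabilities, with an arbitrarily small loss in the exponent $d-6$. This loss was removed from the lower bound in \cite{DP} and from the upper bound in \cite{DNP}. Theorem \ref{hitting} extends the sharp upper bound to Lipschitz and possibly degenerate coefficients. When $d=6$, a bound by $\HH^{d-6}$ says nothing about points. The closest result to Theorem \ref{polar} that we know is that of Dalang, Mueller and Xiao \cite{DMX2}. They showed that the range has zero Lebesgue measure when $d=6$, so that almost every point is polar. As the equation is not invariant under translations of $\R^d$, this does not decide the polarity of any given point.

Our starting point is the method by which Duquesne and Le Gall \cite{DL} bound the Hausdorff measure of random trees. Around a typical point, many independent scales each offer a chance that a ball carries an unusually large mass. Few such balls are needed in a covering, because the total mass is finite. The points at which all scales fail are covered at the finest scale and counted by a first moment. This scheme has its origin in the study of Brownian paths (see \cite{CT}), and for Gaussian fields it was developed in \cite{Tal1,Tal2}. It gains only a logarithmic factor, so it can be applied to a given point only if all other estimates are sharp up to constants. The main new ingredient is an averaging inequality (Lemma \ref{average}), which passes from one scale to the next with a multiplicative loss so close to $1$ that the product of all losses converges.

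Section 2 collects two general tools. In Section 3 we construct coverings for the linear equation. Section 4 establishes the averaging inequality and a sharp small ball estimate for the nonlinear equation. The four theorems are proved in Section 5.

\section{Comparison results}

The first lemma is an elementary form of the density theorems of Rogers and Taylor \cite{RT}; compare Lemma 2.1 in \cite{DL}.

\begin{lemma}\label{comparison}
Let $\mu$ be a finite Borel measure on a finite-dimensional normed space, and let $\theta,\gamma,r_0>0$.
\begin{description}
\item{\rm(i)} If $A$ is a Borel set and $\mu(B(y,r))\leq\theta\varphi(r)$ for all $y\in A$ and $r\leq r_0$, then $\HH^\varphi(A)\geq\mu(A)/\theta$.
\item{\rm(ii)} Consider finitely many balls $B(y_i,\delta_i)$ with $\mu(B(y_i,\delta_i))\geq\theta\delta_i^\gamma$. There is a set $J$ of indices such that the balls $B(y_i,3\delta_i)$, $i\in J$, cover all the given balls, and $\sum_{i\in J}\delta_i^\gamma\leq\langle\mu,1\rangle/\theta$.
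\end{description}
\end{lemma}

\proof (i) A set of diameter $r\leq r_0$ that meets $A$ lies in a ball of mass at most $\theta\varphi(r)$.

(ii) Examine the balls in order of decreasing radius, and keep a ball when it is disjoint from those already kept. The balls kept are disjoint, and every other ball meets one of them whose radius is at least as large. \cq

The second tool is Talagrand's small ball estimate (\cite{Tal1}, Lemma 2.2; see also \cite{Led}, Chapter 7). We write $\osc(X,T)$ for the diameter of $X(T)$.

\begin{lemma}\label{talagrand}
Let $X$ be a separable centered real Gaussian process indexed by $T$, and let $A,s>0$. Suppose that, for the metric $\E[(X_p-X_q)^2]^{1/2}$, the set $T$ has diameter at most $As$ and can be covered by at most $A\theta^{-6}$ balls of radius $\theta s$, for every $\theta\in(0,1]$. Then, with a constant $C$ depending only on $A$,
$$\P(\osc(X,T)\leq\theta s)\geq\exp(-C\theta^{-6}),\qquad\theta\in(0,1].$$
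\end{lemma}

\section{The linear equation}

We first fix some notation. Space-time points denoted by $p$ or $q$ lie in a fixed compact neighborhood of $I$ in $(0,\infty)\times\R$, unless otherwise stated. The scales $\e,\rho,R$ are always assumed to be small enough. Constants $c,C$ may change from line to line, but do not depend on these points or scales. We write $\|\cdot\|_n$ for the norm of $L^n(\P)$, $n\geq2$, and $|A|$ for the Lebesgue measure of $A$. We set $B_r=B(0,r)$. The box $Q(p,s)=\{q:\Delta(p,q)\leq s\}$ has area $4s^6$.

For $S\subset\R_+$, set
$$v_S(p)=\int{\bf 1}_S(s)\,G_p(s,y)\,W(ds,dy),\qquad v=v_{\R_+}.$$
Thus $v$ solves the linear equation, and disjoint sets $S$ give independent fields. We have the standard bounds
\begin{equation}\label{kernel}
c\Delta(p,q)\leq\|G_p-G_q\|_{L^2}\leq C\Delta(p,q),\qquad\|{\bf 1}_SG_p\|_{L^2}\leq C|S|^{1/4}.
\end{equation}
Moreover, if $p=(t,x)$,
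\begin{equation}\label{tail}
\|{\bf 1}_{[0,t-\rho^4]}(G_p-G_q)\|_{L^2}\leq C\Delta(p,q)^2/\rho .
\end{equation}
When $\Delta(p,q)>\rho/2$, this follows from (\ref{kernel}). Otherwise, note that the space and time derivatives of the heat kernel at time $\tau$ have squared $L^2(\R)$ norms $C\tau^{-3/2}$ and $C\tau^{-5/2}$, and integrate over $\tau\geq\rho^4/2$. By (\ref{kernel}) and Kolmogorov's criterion, we also have, uniformly in $S$,
\begin{equation}\label{osc}
\|\osc(v_S,Q(p,s))\|_n\leq C_n\,s .
\end{equation}

Fix $k\geq1$. For $\bp=(p_1,\ldots,p_k)$ with $p_j=(t_j,x_j)$, set
$$\bQ(\bp,s)=\prod_{j=1}^kQ(p_j,s),\qquad S_\bp(\rho)=\bigcup_{j=1}^k[t_j-\rho^4,t_j+\rho^4].$$
Fields and linear maps act on $k$-tuples coordinatewise. For instance $v(\bp)=(v(p_1),\ldots,v(p_k))$. We equip $(\R^d)^k$ with the maximum of the $k$ Euclidean norms. If $S=S_\bp(\rho)$ and $q\in Q(p_j,s)$ with $s\leq\rho$, then (\ref{tail}) gives
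\begin{equation}\label{far}
\|(v-v_S)(q)-(v-v_S)(p_j)\|_n\leq C_n\,s^2/\rho .
\end{equation}

In the rest of this section,
$$r=\e^{11/10},\qquad\Lambda=\log(1/\e).$$
The next proposition is a version of Talagrand's covering in which the radii are confined to $[r,\e]$. This restriction will allow us to use it for the nonlinear equation.

\begin{proposition}\label{cover}
The set $v(\bQ(\bp,\e))$ has a random finite covering by balls with radii $\delta_i\in[r,\e]$ such that
$$\E\Big[\sum_i\delta_i^{6k}\Big]\leq\frac{C\e^{6k}}{\log\Lambda}.$$
\end{proposition}

\proof Let $\mu$ be the image under $v$ of Lebesgue measure on $\bQ(\bp,2\e)$. Its total mass is $C\e^{6k}$. We claim that, for each $\bq\in\bQ(\bp,\e)$, with probability at least $1-C\Lambda^{-2}$ there exists $\delta\in[\e^{21/20},\e/3]$ such that
\begin{equation}\label{heavy}
\mu(B(v(\bq),\delta))\geq c\,\delta^{6k}\log\Lambda .
\end{equation}

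For $1\leq i\leq N:=\lfloor\Lambda/(50\log\Lambda)\rfloor$, set
$$s_i=\e\Lambda^{-2i}\geq\e^{26/25},\qquad S_i=S_\bq(\Lambda s_i)\setminus S_\bq(s_i/\Lambda).$$
The sets $S_i$ are disjoint, so that the events
$$A_i=\{\osc(v_{S_i},Q(q_j,s_i))\leq\theta s_i\hbox{ for every }j\leq k\}$$
are independent. Apply Lemma \ref{talagrand} to the family of all coordinates of the vectors $v_{S_i}(q)-v_{S_i}(q_j)$, for $q\in Q(q_j,s_i)$ and $j\leq k$. By (\ref{kernel}), we get $\P(A_i)\geq\exp(-C_1\theta^{-6})$. Choose $\theta$ so that $C_1\theta^{-6}=\frac12\log\Lambda$. The probability that no $A_i$ occurs is then at most $\exp(-N\Lambda^{-1/2})\leq C\Lambda^{-2}$.

By (\ref{kernel}) and (\ref{far}), the increment of $v-v_{S_i}$ between two points $q,q'$ of $Q(q_j,s_i)$ has standard deviation at most
$$C\min(\Delta(q,q'),s_i/\Lambda)\leq C(\Delta(q,q')\,s_i/\Lambda)^{1/2}.$$
Kolmogorov's criterion gives $\|\osc(v-v_{S_i},Q(q_j,s_i))\|_n\leq C_ns_i\Lambda^{-1/2}$ for every $n$. Hence, outside an event of probability $C\Lambda^{-2}$, this oscillation is at most $\theta s_i$ for all $i$ and $j$. If in addition $A_i$ occurs, then $v$ maps $\bQ(\bq,s_i)$ into $B(v(\bq),2\theta s_i)$. This proves (\ref{heavy}) with $\delta=2\theta s_i$.

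Now cover $\bQ(\bp,\e)$ by at most $C(\e/r)^{6k}$ cells $\bQ(\bq,r)$ centered in this set. Call a cell {\it good} if (\ref{heavy}) holds at its center for some $\delta\in[\e^{21/20},\e/3]$, and its image has diameter at most $\e^{21/20}$. The image of a good cell lies in the ball appearing in (\ref{heavy}). By Lemma \ref{comparison} (ii), the images of all good cells can be covered by balls with radii in $[r,\e]$ such that $\sum\delta_i^{6k}\leq C\e^{6k}/\log\Lambda$.

By the claim and (\ref{osc}), a given cell is bad with probability at most $C\Lambda^{-2}$. If its image has diameter $\omega r$, we cover this image by $C(1+\omega)^{kd}$ balls of radius $r$. The moments of $\omega$ are bounded by (\ref{osc}). By the Cauchy--Schwarz inequality, the expected contribution of all bad cells is at most $C\e^{6k}/\Lambda$. \cq

Proposition \ref{cover} would suffice for the polarity of points. To get the optimal rate in Theorem \ref{polar}, we use the same division into good and bad cells together with a first entrance argument, in which the contributions of the different scales add up.

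\begin{proposition}\label{sausage}
For every $d$, we have $\E|v(Q(p,\e))+B_r|\leq C\e^6r^{d-6}$. If $d=6$, then
$$\E|v(Q(p,\e))+B_r|\leq C\e^6/\Lambda .$$
\end{proposition}

\proof Cover $Q(p,\e)$ by at most $C(\e/r)^6$ cells
$$C_q=[t-r^4,t]\times[x-r^2,x+r^2],\qquad q=(t,x)\in Q(p,\e).$$
By (\ref{osc}), the $L^2$ norm of $|v(C_q)+B_r|$ is at most $Cr^d$. This gives the first assertion.

Let $d=6$, and let $({\cal F}_t)$ be the filtration of the noise. Fix a cell $C_q$. For $1\leq i\leq N:=\lfloor\Lambda/20\rfloor$, set $s_i=2^{-i}\e\geq\e^{21/20}$ and
$$D_i=[t+s_i^4,t+2s_i^4]\times[x-s_i^2,x+s_i^2].$$
These rectangles are disjoint and contained in $Q(p,2\e)$. Let $\nu$ be the sum of their uniform probability measures, and put
$$X(q')=s_i^{-1}\big(\E[v(q')\mid{\cal F}_t]-v(q)\big),\qquad q'\in D_i .$$
This is the Wiener integral of $s_i^{-1}{\bf 1}_{[0,t]}(G_{q'}-G_q)$. Let $q'\in D_i$ and $q''\in D_j$ with $i\leq j$. Split the time axis at $t-\rho^4$, where $\rho=(s_is_j)^{1/2}$. By (\ref{kernel}) and (\ref{tail}), the covariances between coordinates of $X(q')$ and $X(q'')$ are bounded in absolute value by
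$$C(s_j/\rho+\rho/s_i)\leq C\,2^{-(j-i)/2}.$$
So the covariance operator of $X$ in $L^2(\nu)$ has trace at most $CN$ and, by Schur's test, norm at most $C$. Gaussian concentration provides a constant $C_0$ such that $\P(\int|X|^2d\nu>C_0N)\leq e^{-N}$.

Call $C_q$ {\it good} if $\int|X|^2d\nu\leq C_0N$ and $\osc(v,C_q)\leq\e^{21/20}$. This event belongs to ${\cal F}_t$, and its complement has probability at most $C\e^{1/20}$. By the Cauchy--Schwarz inequality, bad cells contribute at most $C\e^{6+1/40}$ to the expected volume.

Let $\mu$ be the image under $v$ of Lebesgue measure on $Q(p,2\e)$, and fix $y\in\R^6$. Suppose that $C_q$ is good and $y\in v(C_q)+B_r$. Then $|y-v(q)|\leq2s_i$ for every $i$. Given ${\cal F}_t$, the coordinates of $v(q')$, for $q'\in D_i$, are independent Gaussian variables with variance of order $s_i^2$. Since $|D_i|=2s_i^6$, we get
$$\E[\mu(B(y,r))\mid{\cal F}_t]\geq c\,r^6\int e^{-C|X|^2}d\nu\geq c\,r^6Ne^{-CC_0}$$
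by Jensen's inequality. Order the cells by increasing $t$, breaking ties in a deterministic way. The event that $C_q$ is the first good cell with $y\in v(C_q)+B_r$ belongs to ${\cal F}_t$. Summing over $q$, we obtain
$$\P\big(y\in v(C_q)+B_r\hbox{ for some good cell}\big)\leq\frac{C}{r^6\Lambda}\,\E[\mu(B(y,r))].$$
It remains to integrate over $y$, using $\int\mu(B(y,r))\,dy=Cr^6\e^6$. \cq

\section{Preliminaries about the nonlinear equation}

We use the following standard estimates (see \cite{Wal,Kho}). For $0<t_0<T$, the moments of $u$ are bounded on $[0,T]\times\R$, and
\begin{equation}\label{holder}
\|u(p)-u(q)\|_n\leq C_n\Delta(p,q),\qquad p,q\in[t_0,T]\times\R .
\end{equation}
In particular (\ref{osc}) also holds for $u$.

Let $u^S$ be the solution of (\ref{spde}) when $\dot W$ is replaced by ${\bf 1}_{\{t\notin S\}}\dot W$. By Picard iteration, $u^S$ is a function of the noise outside $S\times\R$. It is therefore independent of $v_S$.

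The next lemma is proved by freezing the coefficient, a device used by Fournier and Printems \cite{FP} to obtain absolute continuity. Linearizations such as (ii) are well known; see \cite{FKM,DMX2}.

\begin{lemma}\label{linear}
\begin{description}
\item{\rm(i)} If $S=S_\bp(\rho)$, then for every $q$,
$$\|u(q)-u^S(q)-\sigma(u(q))v_S(q)\|_n\leq C_n\rho^2,\qquad\|u(q)-u^S(q)\|_n\leq C_n\rho .$$
\item{\rm(ii)} If $q\in Q(p,\e)$, then
$$\|u(q)-u(p)-\sigma(u(p))(v(q)-v(p))\|_n\leq C_n\e^{4/3}.$$
\end{description}
\end{lemma}

\proof Let $q=(t,x)$ and $S=S_\bp(\rho)$. We first show that
\begin{equation}\label{freeze}
\Big\|\int{\bf 1}_SG_q\,\sigma(u)\,dW-\sigma(u(q))v_S(q)\Big\|_n\leq C_n\rho^2 .
\end{equation}
It is enough to treat one component $J$ of $S$. Let $s$ be its left endpoint; we may assume that $s<t$. By Burkholder's inequality and (\ref{holder}),
\begin{align*}
\Big\|\int{\bf 1}_JG_q\,\big(\sigma(u)-\sigma(u(s,x))\big)dW\Big\|_n^2
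&\leq C_n\int_Jds'\!\int dy\,G_q(s',y)^2(\rho^2+|y-x|)\\
&\leq C_n\int_{J\cap[0,t]}\big(\rho^2(t-s')^{-1/2}+1\big)ds'\leq C_n\rho^4 .
\end{align*}
Furthermore $\|v_J(q)\|_{2n}^2\leq C_n\rho^4(t-s)^{-1/2}$, whereas
$$\|\sigma(u(s,x))-\sigma(u(q))\|_{2n}^2\leq C_n(t-s)^{1/2}.$$
H\"older's inequality completes the proof of (\ref{freeze}).

(i) Set $f(t)=\sup_x\|u(t,x)-u^S(t,x)\|_n^2$ and $\kappa(t)=t^{-1/2}$. Subtracting the two integral equations gives
$$\Big\|u(q)-u^S(q)-\int{\bf 1}_SG_q\,\sigma(u)\,dW\Big\|_n^2\leq C_n\,g(t),\qquad\hbox{where }g=\kappa*f .$$
Hence $f\leq C_n(\kappa*{\bf 1}_S+g)$ on $[0,T]$. Since $\kappa*\kappa=\pi$, it follows that $g\leq C_n(|S|+\kappa*g)$. The function $g$ is bounded, so Gronwall's lemma gives $g\leq C_n|S|\leq C_n\rho^4$. Together with (\ref{freeze}), this proves the first bound. The second one follows because $\|v_S(q)\|_{2n}\leq C_n\rho$.

(ii) Take $\rho=\e^{2/3}$ and $S=S_p(\rho)$. In $L^n$, the initial condition and the drift contribute $O(\e^2)$ to $u(q)-u(p)$, since $\|G_q-G_p\|_{L^1}\leq C\e^2$. By (\ref{tail}), the stochastic integral over times outside $S$ contributes $O(\e^2/\rho)$. By (\ref{freeze}), the remaining part is
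$$\sigma(u(q))v_S(q)-\sigma(u(p))v_S(p)+O(\rho^2).$$
Replacing $\sigma(u(q))$ by $\sigma(u(p))$ costs $O(\e\rho)$. Replacing then $v_S$ by $v$ costs $O(\e^2/\rho)$, by (\ref{far}). All these errors are $O(\e^{4/3})$. \cq

An event depending on a small parameter $\e$ is said to hold {\it with overwhelming probability} (w.o.p.) if its complement has probability $O(\e^\infty)$. This means at most $C_M\e^M$ for every $M$, uniformly in the other parameters. If $\|X\|_n\leq C_n\e^\alpha$ for every $n$, and $\beta<\alpha$, then $|X|\leq\e^\beta$ w.o.p. The bounds of this kind that we need for $u$, $v$ and $v_S$ hold simultaneously at all points of a box. To see this, take a union bound over a grid of $\Delta$-mesh $\e^3$. By (\ref{osc}), w.o.p. the oscillations on all cells of this grid are at most $\e^2$.

We now fix $k\geq1$, $\eta>0$, $\ell\geq1$ and a compact set $K$ on which $\sigma$ has rank at least $\ell$. Constants may depend on these data. We say that $\bp\in I^k$ is {\it separated} if $\Delta(p_i,p_j)\geq\eta$ whenever $i\neq j$. On $K$, the $\ell$-th largest singular value of $\sigma$ is bounded below by some $\alpha>0$. For $z\in K$, let $L_z$ be the span of left singular vectors associated with the $\ell$ largest singular values of $\sigma(z)$. Every $y\in L_z$ can be written as $\sigma(z)a$ with $|a|\leq|y|/\alpha$.

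The following inequality says that, where $u$ is close to $z$, it can be translated along $L_z$ at almost no cost.

\begin{lemma}\label{average}
Let $z\in K$ and let $\bp$ be separated. Let $A\subset\bQ(\bp,R)$ and $\Gamma\subset B(z,R)^k$ be deterministic compact sets. Let $Y$ be uniform on $(L_z\cap B_R)^k$ and independent of $W$. Then, uniformly in $z,\bp,A,\Gamma$,
$$\P(u(A)\cap\Gamma\neq\varnothing)\leq(1+R^{1/5})\,\P\big(Y\in\Gamma-u(A)+B_{2R^{7/5}}\big)+O(R^\infty).$$
\end{lemma}

\proof Fix $y\in(L_z\cap B_R)^k$, and write $y_j=\sigma(z)a_j$ with $|a_j|\leq R/\alpha$. Set $\rho=R^{3/4}$ and $S=S_\bp(\rho)$. Let $\chi$ be a fixed smooth function, supported in $Q(0,1)$ and equal to $1$ on $Q(0,1/2)$. Put
$$f(t,x)=\sum_{j=1}^ka_j\,\chi\Big(\frac{t-t_j}{\rho^4},\frac{x-x_j}{\rho^2}\Big),\qquad h=(\partial_t-\partial_x^2)f .$$
Then $h$ is supported in $S\times\R$, and $\|h\|_{L^2}\leq CR/\rho=CR^{1/4}$. Since $\bp$ is separated, $f=a_j$ on $Q(p_j,R)$.

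For a function or an event of the noise, we use a tilde to indicate that $\dot W$ is replaced by $\dot W+h$. The Cameron--Martin formula reads
$$\P(\widetilde F)=\E[{\bf 1}_FZ],\qquad Z=\exp\Big(\int h\cdot dW-\frac12\|h\|_{L^2}^2\Big).$$
We have $Z\geq(1+R^{1/5})^{-1}$ w.o.p. Hence, for every event $F$,
\begin{equation}\label{cm}
\P(F)\leq(1+R^{1/5})\,\P(\widetilde F)+O(R^\infty).
\end{equation}
Since $\E[Z^2]\leq2$, we also have $\|\widetilde X\|_n\leq2\|X\|_{2n}$ for every function $X$ of the noise.

The shift leaves $u^S$ unchanged and turns $v_S$ into $v_S+f$. Let $q\in Q(p_j,R)$. Lemma \ref{linear} (i) and its shifted version give, in every $L^n$,
\begin{align*}
u(q)&=u^S(q)+\sigma(u(q))\,v_S(q)+O(\rho^2),\\
\widetilde u(q)&=u^S(q)+\sigma(\widetilde u(q))\,(v_S(q)+a_j)+O(\rho^2).
\end{align*}
Both $\widetilde u(q)-u(q)$ and $v_S(q)$ are $O(\rho)$ in every $L^n$. Subtracting, we get
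$$\|\widetilde u(q)-u(q)-\sigma(\widetilde u(q))a_j\|_n\leq C_n\rho^2=C_nR^{3/2}.$$
As $\widetilde u$ also satisfies (\ref{osc}), it follows that w.o.p.
$$|\widetilde u(q)-u(q)-\sigma(\widetilde u(q))a_j|\leq R^{7/5}\quad\hbox{for all }j\leq k\hbox{ and }q\in Q(p_j,R).$$
Suppose that this holds and that $\widetilde u(\bq)\in\Gamma$ for some $\bq\in A$. Then $|\sigma(\widetilde u(q_j))a_j-y_j|\leq CR^2$ for each $j$, and thus $y\in\Gamma-u(A)+B_{2R^{7/5}}$. Apply (\ref{cm}) to $F=\{u(A)\cap\Gamma\neq\varnothing\}$, and average the resulting inequality over $y$. \cq

\begin{proposition}\label{small}
There is a constant $C$ such that, for all $z\in K$, all separated $\bp$ and all $r>0$,
$$\P\big(|u(p_j)-z|\leq r\hbox{ for every }j\leq k\big)\leq C\,r^{k\ell}.$$
\end{proposition}

\proof Denote this probability by $r^{k\ell}m(r)$. For small $r$, set
$$R=r^{5/6},\qquad r'=r+2R^{7/5}=r(1+2r^{1/6}),\qquad\psi(r)=R+r'\leq R(1+3r^{1/6}).$$
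Apply Lemma \ref{average} with $A=\{\bp\}$ and $\Gamma=B(z,r)^k$. Given $W$, the probability that $Y_j\in B(z-u(p_j),r')$ for every $j$ is at most $(r'/R)^{k\ell}$. It vanishes unless $|u(p_j)-z|\leq\psi(r)$ for every $j$. Hence there is $r_*>0$, independent of $z$ and $\bp$, such that for $r\leq r_*$,
$$m(r)\leq(1+Cr^{1/6})\,m(\psi(r))+Cr,\qquad\psi(r)\geq2r .$$
Iterate $\psi$, starting from $r$, until the value exceeds $r_*$. At this last value, $m$ is at most $r_*^{-k\ell}$. The earlier values $r_i$ grow at least geometrically, so $\sum r_i^{1/6}$ is bounded independently of $r$. It follows that $m$ is bounded. \cq

\section{The range of the nonlinear equation}

We keep the notation of Section 4. Let $\pi_z$ be the orthogonal projection onto $L_z$, and let $\lambda$ be Lebesgue measure on $(L_z)^k$. The next proposition bounds the probability of a hit in a small box by a quantity that involves only the linear equation.

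\begin{proposition}\label{transfer}
Let $z\in K$, let $\bp$ be separated, and set $\bQ=\bQ(\bp,\e)$ and $r=\e^{11/10}$. Then, uniformly over $z$, $\bp$ and compact sets $\Gamma\subset B(z,\e)^k$,
$$\P(u(\bQ)\cap\Gamma\neq\varnothing)\leq C\,\E[\Theta]+O(\e^\infty),$$
where
$$\Theta=\lambda\big(\pi_z(\Gamma-\sigma(z)v(\bQ)+B_r)\big).$$
\end{proposition}

\proof Set $R=\e^{4/5}$ and $S=S_\bp(\e^{5/6})$. Note that $2R^{7/5}=2\e^{28/25}\leq r/4$. By Lemma \ref{average}, it is enough to bound the probability of
$$F=\{Y\in\Gamma-u(\bQ)+B_{r/4}\}.$$

W.o.p., we have $\osc(u,Q(p_j,\e))\leq R$ and $|u(p_j)-u^S(p_j)|\leq R$ for every $j$. The second bound uses Lemma \ref{linear} (i) and $5/6>4/5$. If these bounds hold, $F$ implies that $|u(p_j)-z|\leq4R$ for every $j$. It then also implies the event
$$H=\{|u^S(p_j)-z|\leq5R\hbox{ for every }j\leq k\}.$$
Proposition \ref{small}, applied with radius $6R$, gives $\P(H)\leq CR^{k\ell}$.

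Next consider, for $q\in Q(p_j,\e)$, the difference
$$u(q)-u(p_j)-\sigma(z)(v_S(q)-v_S(p_j)).$$
On the event $\{|u(p_j)-z|\leq4R\}$, it is a sum of three errors. The error in Lemma \ref{linear} (ii) has order $\e^{4/3}$. Replacing $\sigma(u(p_j))$ by $\sigma(z)$ gives an error of order $R\e=\e^{9/5}$. Replacing $v$ by $v_S$ gives an error of order $\e^{7/6}$, by (\ref{far}). All three exponents exceed $11/10$. Thus, on this event and outside a set of probability $O(\e^\infty)$, the difference is at most $r/4$ for all $q\in Q(p_j,\e)$.

Up to a set of probability $O(\e^\infty)$, the event $F$ therefore implies that $H$ occurs and that $Y=\pi_zY$ belongs to a translate of
$$\pi_z(\Gamma-\sigma(z)v_S(\bQ)+B_{r/2}),$$
the translation being a function of $W$. Let $\Theta_S$ be the $\lambda$-measure of this set. The density of $Y$ is at most $CR^{-k\ell}$, and $\Theta_S$ is independent of $H$. Hence
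$$\P(F)\leq\P(H)\,\E\big[\min(1,CR^{-k\ell}\Theta_S)\big]+O(\e^\infty).$$
Finally, (\ref{far}) shows that w.o.p. $\sigma(z)v_S(\bQ)$ lies in a translate of $\sigma(z)v(\bQ)+B_{r/2}$, and then $\Theta_S\leq\Theta$. The result follows from the bound on $\P(H)$. \cq

\noindent{\bf Proof of Theorems \ref{polar} and \ref{hitting}.} Take $k=1$, and take $\ell=6$ in the case of Theorem \ref{polar}. It is enough to consider small $r$. Set $\e=r^{10/11}$, and apply Proposition \ref{transfer} with $\Gamma=B(z,r)$.

By the singular value decomposition, $\pi_z\sigma(z)v=Dv'$ in suitable orthonormal coordinates of $L_z$. Here $v'$ has the law of the field $v$ in dimension $\ell$, and $D$ is diagonal with entries in $[\alpha,C]$. Hence
$$\Theta\leq C\,|v'(Q(p,\e))+B_{2r/\alpha}|\leq C\,|v'(Q(p,\e))+B_r|.$$
We use Proposition \ref{sausage} and sum over $C\e^{-6}$ boxes that cover $I$. This gives, uniformly in $z\in K$,
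$$\P(u(I)\cap B(z,r)\neq\varnothing)\leq
\begin{cases}C/\log(1/r)&\hbox{if }\ell=6,\\ C\,r^{\ell-6}&\hbox{if }\ell\geq7.\end{cases}$$
The first case is the bound of Theorem \ref{polar}. Polarity follows by taking $K=\{z\}$, letting $r\to0$ and exhausting $(0,\infty)\times\R$ by rectangles. Theorem \ref{hitting} follows from the second case, by covering $A$ with small balls centered in $A$. \cq

\noindent{\bf Proof of Theorem \ref{multiple}.} Let $K$ be a compact set on which $\sigma$ is invertible, so that $\ell=d$. By countable exhaustion, it is enough to show that the following event $F$ has probability zero: there are $q_1,\ldots,q_k\in I$, at mutual distances at least $2\eta$, such that $u(q_1)=\cdots=u(q_k)\in K$.

For $z\in K$, set
$$\Gamma_z=\{(y,\ldots,y):y\in B(z,\e)\}.$$
Using $\e$-nets of $K$ and $I$, we cover $F$ by at most $C\e^{-d-6k}$ events of the form $\{u(\bQ(\bp,\e))\cap\Gamma_z\neq\varnothing\}$, with $z\in K$ and $\bp$ separated. Let $r=\e^{11/10}$. If $B$ is a ball of $(\R^d)^k$ with radius $\delta\in[r,\e]$, then $\Gamma_z-\sigma(z)B+B_r$ lies in a translate of $\Gamma_z+B_{C\delta}$. Its volume is thus at most
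$$C\e^d\delta^{(k-1)d}\leq C\e^d\delta^{6k}.$$
Summing over the covering of Proposition \ref{cover}, we get $\E[\Theta]\leq C\e^{d+6k}/\log\log(1/\e)$. Proposition \ref{transfer} now yields
$$\P(F)\leq\frac{C}{\log\log(1/\e)},$$
and we let $\e\to0$. \cq

\noindent{\bf Proof of Theorem \ref{gauge}.}

\noindent{\bf Upper bound.} Let $\e=2^{-n}$ and $r=\e^{11/10}$, and cover $I$ by $C\e^{-6}$ boxes $Q=Q(p,\e)$ with $p\in I$. By Lemma \ref{linear} (ii) and the Borel--Cantelli lemma, a.s. for all large $n$ and all these boxes,
$$u(Q)\subset u(p)+\sigma(u(p))(v(Q)-v(p))+B_r .$$
Apply Proposition \ref{cover} with $k=1$ to each box, and let $(\delta_i)$ be the list of all radii obtained. The variables
$$\Sigma_n=\log\log(1/\e)\sum_i\delta_i^6$$
have bounded expectations. Set $M=1+\sup_I\|\sigma(u)\|$. Since $\delta_i\geq r$, the set $u(I)$ is covered for large $n$ by balls of radii $M\delta_i$, and $\sum_i\varphi(2M\delta_i)\leq CM^6\Sigma_n$. By Fatou's lemma, $\liminf\Sigma_n<\infty$ a.s. This proves (i).

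\medskip
\noindent{\bf Lower bound.} Assume that $d\geq7$ and that $\sigma$ is invertible. Fix $p\in I$, and set
$$T(r)=|\{q\in I:|v(q)-v(p)|\leq r\}|.$$
We first bound $T(r)$ by the moment argument of \cite{Tal1,LX}. Let $q_0=p$ and $q_1,\ldots,q_n\in I$ be distinct, and set $\rho=c\min_{i<n}\Delta(q_n,q_i)$ with $c$ small. Let $f$ be the function $\chi$ rescaled to the box $Q(q_n,\rho)$, and let $h=(\partial_t-\partial_x^2)f$. Then $\|h\|_{L^2}\leq C/\rho$, $\langle G_{q_n},h\rangle=1$, and $\langle G_{q_i},h\rangle=0$ for $i<n$. Hence, given $v(q_0),\ldots,v(q_{n-1})$, the coordinates of $v(q_n)$ are independent with variance at least $c\rho^2$. Since $d>6$,
$$\int_I\min(1,(Cr/\rho)^d)\,dq_n\leq Cnr^6 .$$
By induction, $\E[T(r)^n]\leq n!\,(Cr^6)^n$. So $T(r)/r^6$ has an exponential moment that is bounded in $r$. The Borel--Cantelli lemma along dyadic radii gives
\begin{equation}\label{density}
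\limsup_{r\to0}\frac{T(r)}{\varphi(r)}<\infty\quad\hbox{a.s.}
\end{equation}

We next compare the increments of $u$ and $v$ at $p$. The set $\{q:s\leq\Delta(p,q)\leq2s\}$ is covered by $Cs^{-3/2}$ boxes of radius $s^{5/4}$ centered in this set. W.o.p., the oscillation of $v$ on each of them is at most $s^{5/4-1/100}$. By the lower bound in (\ref{kernel}), the probability that $|v(q)-v(p)|\leq(2s)^{5/4}$ somewhere in this set is at most
$$Cs^{-3/2}s^{d(1/4-1/100)}+O(s^\infty)\leq Cs^{1/10}.$$
Summing over dyadic $s$, we see that a.s. $|v(q)-v(p)|\geq\Delta(p,q)^{5/4}$ for all $q$ near $p$. In the same way, Lemma \ref{linear} (ii) shows that a.s., for all $q$ near $p$,
$$|u(q)-u(p)-\sigma(u(p))(v(q)-v(p))|\leq\Delta(p,q)^{13/10}.$$
Since $13/10>5/4$ and $\sigma(u(p))$ is invertible, there is a random $c_p>0$ such that $|u(q)-u(p)|\geq c_p|v(q)-v(p)|$ near $p$.

Combine this with (\ref{density}) and Fubini's theorem. Almost surely, for almost every $p\in I$, there is an integer $N$ such that
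$$|\{q\in I\cap Q(p,1/N):|u(q)-u(p)|\leq r\}|\leq N\varphi(r)\quad\hbox{for all }r\leq1/N .$$
We may therefore choose $N$, and a compact set $A\subset I$ with positive area and $\Delta$-diameter at most $1/N$, such that this bound holds for all $p\in A$. Apply Lemma \ref{comparison} (i) to the image under $u$ of Lebesgue measure on $A$. We get
$$\HH^\varphi(u(I))\geq\HH^\varphi(u(A))\geq|A|/N>0,$$
which proves (ii). \cq

\end{document}
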